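\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\cU{\mathcal U}
\newcommand\cT{\mathcal T}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rmq}{Remark}[section]

\begin{document}

\title[Local smoothing outside a convex obstacle]{Sharp local smoothing for the wave equation outside a 2D convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $p\geq 2$ and up to an arbitrarily small loss, the $L^p$ space-time regularity of Dirichlet waves outside a smooth strictly convex obstacle in the plane. Sogge's local smoothing estimate holds there for $p\geq 14/3$ and fails for every $2<p<14/3$. The counterexample is a wave packet, reminiscent of those of \cite{ILP}, which undergoes a single, nearly grazing reflection. It also shows that local smoothing fails in every smooth non-convex domain, in any dimension.
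\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^d$, $d\geq 2$, be a connected open set with smooth boundary, and consider the Dirichlet problem
\begin{equation}\label{WE}
\left\{\begin{array}{l}
(\partial_t^2-\Delta)u=0\quad\text{in }\R\times\Omega,\\
u|_{t=0}=u_0,\quad \partial_tu|_{t=0}=u_1,\\
u|_{\R\times\partial\Omega}=0.
\end{array}\right.
\end{equation}
Write $U(t)=e^{-it\sqrt{-\Delta}}$ for the half-wave group and $\chi_h=\chi(h\sqrt{-\Delta})$, where $\chi\in C_0^\infty((0,\infty))$ equals $1$ near $1$. Given $T>0$ and $p\geq2$, the local smoothing problem asks for which $\beta$ one has
\begin{equation}\label{LS}
\|U(t)\chi_hf\|_{L^p([0,T]\times\Omega)}\leq Ch^{-\beta}\|f\|_{L^p(\Omega)},\qquad 0<h<1.
\end{equation}

When $\Omega=\R^d$, the sharp loss at a fixed time is $(d-1)(\frac12-\frac1p)$ (\cite{Mi,Pe}, and \cite{SSS} on manifolds). Sogge \cite{So} conjectured that integration in time lowers it, so that \eqref{LS} holds whenever
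\begin{equation}\label{free}
\beta>\max\Big\{0,\ (d-1)\Big(\frac12-\frac1p\Big)-\frac1p\Big\}.
\end{equation}
This implies the Bochner--Riesz, restriction and Kakeya conjectures. After the decoupling theorems \cite{Wo,BD}, the planar case was proved by Guth, Wang and Zhang \cite{GWZ}, and extended to compact surfaces without boundary by Gao, Liu, Miao and Xi \cite{GLMX}. A proof in higher dimensions has recently been announced, see \cite{OA,Wa}. On manifolds of dimension $d\geq3$ the range of $p$ can be smaller \cite{MS}; see \cite{BHS,GHLW} for positive results there, and \cite{RS} for rough coefficients.

Among domains with boundary, the exterior of a strictly convex obstacle is usually the closest to free space. Each ray meets the boundary at most once, and reflection does not focus plane waves. Using the Melrose--Taylor parametrix \cite{MT}, Smith and Sogge showed that the fixed time $L^p$ estimates \cite{SS94} and the Strichartz estimates \cite{SS95} keep their Euclidean exponents. To our knowledge, nothing better than the fixed time exponent was known for \eqref{LS} in this setting, nor any obstruction to \eqref{free}. We solve this problem in dimension two, and the answer differs from \eqref{free}.

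Let $\Theta\subset\R^2$ be a compact convex set whose boundary is smooth and has positive curvature, and set
\begin{equation}\label{betap}
\beta(p)=\max\Big\{\frac14\Big(\frac12-\frac1p\Big),\ \frac12-\frac2p\Big\}.
\end{equation}
The two expressions agree at $p=14/3$.

\begin{thm}\label{thm1}
Let $\Omega=\R^2\setminus\Theta$, $T>0$ and $2\leq p\leq\infty$. If \eqref{LS} holds, then $\beta\geq\beta(p)$. In particular, at least $1/16$ of a derivative is lost in $L^4$.
\end{thm}

\begin{thm}\label{thm2}
Let $\Omega=\R^2\setminus\Theta$, $T>0$ and $2\leq p\leq\infty$. Then \eqref{LS} holds for every $\beta>\beta(p)$.
\end{thm}

\begin{rmq}
The Euclidean range \eqref{free} is therefore valid for $p\geq14/3$ and for no $p\in(2,14/3)$. For $2<p<\infty$ we do not decide whether \eqref{LS} holds with $\beta=\beta(p)$.
\end{rmq}

\begin{rmq}
For $2<p<\infty$ one has $\beta(p)+1/p<1/2$. By Sobolev embedding in $t$, Theorem \ref{thm2} gives $\|\sup_{0<t<T}|U(t)\chi_hf|\,\|_{L^p}\leq Ch^{-s}\|f\|_{L^p}$ for some $s<1/2$. In $\R^2$, this is the estimate behind Bourgain's circular maximal theorem.
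\end{rmq}

The counterexample is local and needs only one concave direction, so it extends as follows.

\begin{thm}\label{thm3}
Let $d\geq2$ and let $\Omega\subset\R^d$ be a smooth connected open set which is not convex. If \eqref{LS} holds for some $T>0$, then $\beta\geq\frac14(\frac12-\frac1p)$. Hence the range \eqref{free} fails in $\Omega$ for
\[
2<p<\frac{2(4d-1)}{4d-5},
\]
an interval which contains the critical exponent $2d/(d-1)$.
\end{thm}

We make no claim of optimality for $d\geq 3$.

We use the reflection phase and rescaled variables from the work of Ivanovici, Lebeau and Planchon \cite{ILP} on Strichartz estimates inside a convex domain. They encode each reflection by a factor $e^{-iL(\omega)}$, where $\omega$ is the spectral variable of the Airy operator. They then choose a wave packet localized in $\omega$, living at distance $a$ from the boundary, and tune its width and the value of $a$ against the phase $L$, so that it concentrates again after each reflection. The same phase governs reflection outside an obstacle, where it acts only once. We tune our packet so that this one reflection cancels its curvature, which leads to $a=h^{1/2}$, the scale of the cusps in \cite{Iv1}. An incoming front of length $h^{1/4}$ is turned into a Knapp packet of width $h^{1/2}$, which keeps that width for a time of order one. Averaging in time does not reduce this concentration.

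For Theorem \ref{thm2} we write the grazing part of the propagator as a free wave plus two terms carrying $e^{\mp iL}-1$. This replaces the Airy--Poisson sum of \cite{ILP,ILLP}. The underlying modes are those of Melrose and Taylor; we construct them in the global form that we need. After rescaling, a reflected wave involves two different frequencies, one for the reflection and a lower one for the subsequent propagation. We insert an auxiliary evolution between the two stages and apply the theorem of \cite{GLMX} at each frequency.

Throughout, $A\lesssim B$ stands for $A\leq CB$ with $C$ independent of $h$ and of the scales $a,b,b'$ introduced below, and $A\sim B$ for $A\lesssim B\lesssim A$. A function or kernel is \emph{negligible} if it is $O(h^\infty)$ with all its derivatives. We may assume that $h$ is small, and the frequency $\tau$ always satisfies $\tau\sim1/h$.

\section{The half-wave propagator: grazing modes and parametrix}

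In this section $\Omega=\R^2\setminus\Theta$.

\subsection{Airy functions and the reflection phase}
As in \cite{ILP}, set
\[
A(z)=Ai(-z),\qquad A_\pm(z)=e^{\mp i\pi/3}Ai(e^{\mp i\pi/3}z).
\]
Then $A=A_++A_-$ and $A_-(z)=\overline{A_+(\bar z)}$. For $z\gtrsim1$, $A_\pm(z)$ is the product of $z^{-1/4}e^{\pm\frac23iz^{3/2}}$ and an elliptic symbol of order $0$. The phase $L$ of \cite[Lemma 1]{ILP} is real on $\R$ and satisfies
\begin{equation}\label{L}
e^{-iL}=-\frac{A_-}{A_+},\qquad L(\omega)=\frac43\omega^{3/2}+\frac\pi2-B(\omega^{3/2})\quad(\omega\geq1),
\end{equation}
where $B$ is a symbol of order $-1$. Define
\[
m_\pm=e^{\mp iL}-1=-A/A_\pm .
\]
The function $A_+$ has no zero in $\operatorname{Im}z\geq0$, so $m_+$ is holomorphic there. The classical asymptotics of $Ai$ give, for $0\leq\arg z\leq\pi$ and $j\geq0$,
\begin{equation}\label{airy}
|A_+^{(j)}(z)|\lesssim\langle z\rangle^je^{-\frac23\operatorname{Im}z^{3/2}},\qquad
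|m_+^{(j)}(z)|\lesssim\langle z\rangle^je^{\frac43\operatorname{Im}z^{3/2}}.
\end{equation}
In particular, for real $z,z'\geq\omega$ and with $\omega_-=\max(0,-\omega)$,
\begin{equation}\label{airyreal}
|m_\pm(\omega)A_\pm(z)|\lesssim e^{-\frac23\omega_-^{3/2}},\qquad |m_\pm(\omega)A_\pm(z)A_\pm(z')|\lesssim1.
\end{equation}
Derivatives obey the same bounds up to polynomial factors.

\subsection{Grazing modes}
Let $e(\varphi)=(\cos\varphi,\sin\varphi)$ and $n(\varphi)=e'(\varphi)$. Let $\gamma(y)$ be the point of $\partial\Theta$ where the counterclockwise unit tangent is $e(y)$, and put the origin at $\gamma(0)$. Then
\[
X=\gamma(y)-x\,n(y),\qquad x\geq0,\quad y\in\R,
\]
defines coordinates on the universal cover of $\overline\Omega$, and $x$ is the distance to the boundary. We fix a large compact rectangle $\cU$ in these coordinates.

Consider a family of lines $\{X\cdot n(\varphi)=q(\varphi,E)\}$, with $q$ smooth and
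\begin{equation}\label{q}
q(\varphi,0)=\gamma(\varphi)\cdot n(\varphi),\qquad\partial_Eq>0.
\end{equation}
They are tangent to $\Theta$ for $E=0$, and enter it to a depth $\sim E$ for $E>0$. Set
\[
\Phi(X,\varphi,E)=X\cdot e(\varphi)-\int_0^\varphi q(\varphi',E)\,d\varphi'.
\]
Fix $\chi_0\in C_0^\infty((-3,3))$ equal to $1$ on $[-2,2]$. The proof of the next lemma is in the Appendix.

\begin{lemma}\label{modes}
There are $E_0>0$, a function $q$ satisfying \eqref{q}, and smooth real functions $\theta,\zeta$ defined near $\cU\times[-E_0,E_0]$, with the following properties.
\begin{enumerate}
\item[(i)] $\zeta=E+x\zeta_1$ with $\zeta_1$ smooth and positive. The critical points of $\varphi\mapsto\Phi$ in $|\varphi-y|<3$ lie in $|\varphi-y|<2$. Where $\zeta>0$ there are exactly two, with critical values
\[
\psi_\pm=\theta\pm\tfrac23\zeta^{3/2},
\]
and at these points $\mp\partial_\varphi^2\Phi\sim\zeta^{1/2}$.
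\item[(ii)] If $\alpha(X,\varphi,E,\tau)$ is a classical symbol of order $0$ supported in $|\varphi-y|<3$, then $\int e^{i\tau\Phi}\alpha\,d\varphi$ differs by a negligible term from
\begin{equation}\label{G}
G=\tau^{-1/3}e^{i\tau\theta}\big(g_0A(\tau^{2/3}\zeta)+\tau^{-1/3}g_1A'(\tau^{2/3}\zeta)\big),
\end{equation}
where $g_j(X,E,\tau)$ are classical symbols of order $0$.
\item[(iii)] One can choose $\alpha=\chi_0(\varphi-y)\tilde\alpha(\varphi,E,\tau)$, where $\tilde\alpha$ has a positive leading term, so that $g_1$ is negligible on $\{x=0,\ E\geq0\}$.
\end{enumerate}
\end{lemma}

From now on $G$ corresponds to the amplitude in (iii). Define $G_\pm$ by replacing $A$ with $A_\pm$ in \eqref{G}. With $\omega=\tau^{2/3}E$, set
\begin{equation}\label{W}
W=G+m_+(\omega)G_+=G_-+e^{-iL(\omega)}G_+ .
\end{equation}

\begin{lemma}\label{quasi}
On $\cU$, both $(\Delta+\tau^2)W$ and $W|_{x=0}$ are negligible.
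\end{lemma}

\begin{proof}
By the Airy equation, $\Delta+\tau^2$ maps \eqref{G} to an expression of the same form with classical symbols $k_0,k_1$, and these do not change when $A$ is replaced by $A_+$. Each $e^{i\tau\Phi}$ solves the Helmholtz equation, and $\Phi$ has no critical point where $\chi_0'\neq0$. So $(\Delta+\tau^2)G$ is negligible, which forces the coefficients in the expansions of $k_0,k_1$ to vanish where $\zeta>0$. Since $\zeta\geq E$ on $\cU$, we get $k_j=O(\tau^2E_-^N+\tau^{-N})$ for all $N$, and the first claim follows from \eqref{airyreal}. On $x=0$ the terms in $g_0$ cancel. There $g_1=O(E_-^N+\tau^{-N})$, and we conclude in the same way.
\end{proof}

\subsection{Rescaled variables}
Let $h^{2/3}\leq a\leq E_0$ and $a\leq b\lesssim1$. We describe $G_\pm$ for $E$ near $a$, in the region $b/4\leq\zeta(X,a)\leq4b$. This region may extend slightly into the obstacle. Set
\[
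u_\pm=\psi_\pm(X,a),\qquad z_\pm=\partial_E\psi_\pm(X,a).
\]
The line with parameters $(\varphi,a)$ touches its envelope at $\gamma_a(\varphi)=q\,n-(\partial_\varphi q)\,e$. If $\varphi$ is the critical point giving $\psi_\pm(X,a)$, then $X$ is on this line and $\partial^2_\varphi\Phi=-(X-\gamma_a(\varphi))\cdot e(\varphi)$. Hence, for some $r\sim\sqrt b$,
\begin{equation}\label{ray}
X=\gamma_a(\varphi)\pm re(\varphi),\qquad u_\pm=c_a(\varphi)\pm r,\qquad z_\pm=-\int_0^\varphi\partial_Eq(\varphi',a)\,d\varphi',
\end{equation}
where $c_a(\varphi)=\Phi(\gamma_a(\varphi),\varphi,a)$ is smooth and $c_a(\varphi)=O(|\varphi|+a)$. So $(u_\pm,z_\pm)$ are coordinates, $X$ is a smooth function of them uniformly in $a$, and
\begin{equation}\label{jac}
dX=r\,(\partial_Eq)^{-1}du_\pm dz_\pm\sim\sqrt b\,du_\pm dz_\pm .
\end{equation}
We drop the sign from $u,z$ when it is clear.

\begin{lemma}\label{taylor}
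There is $c>0$ such that, for $|E-a|\leq cb$,
\begin{align*}
\psi_\pm(X,E)&=u+(E-a)z+b^{-1/2}(E-a)^2\rho_\pm\Big(\frac u{\sqrt b},\frac z{\sqrt b},\frac Eb\Big),\\
G_\pm&=\tau^{-1/2}b^{-1/4}e^{i\tau\psi_\pm}\sigma_\pm\Big(\frac u{\sqrt b},\frac z{\sqrt b},\frac Eb,h\tau\Big),
\end{align*}
where $\rho_\pm$, $\sigma_\pm$ and all their derivatives are uniformly bounded. Moreover $|\partial_1\rho_\pm|\sim1$ at $E=a$. The same holds for any other symbols $g_0,g_1$ in \eqref{G}.
\end{lemma}

\begin{proof}
We have $|\nabla\psi_+|=|\nabla\psi_-|=1$, hence $\nabla\theta\cdot\nabla\zeta=0$. By \eqref{ray}, $\partial_uX=e(\varphi)=\nabla\psi_\pm(X,a)$, so $\partial_u\zeta=\pm\zeta^{1/2}|\nabla\zeta|^2$ at $E=a$. Since $\gamma_a'=c_a'e$, we also have $\partial_zX=O(r)$. Thus $\partial_{u,z}\zeta=O(\sqrt b)$ for $|E-a|\leq cb$, and all other derivatives of $\zeta$ in $(u,z,E)$ are bounded. As a function of $(u/\sqrt b,z/\sqrt b,E/b)$, the quotient $\zeta/b$ is therefore of size one with bounded derivatives. This gives the form of $G_\pm$. It also shows that $\sqrt b\,\partial_E^2\psi_\pm$ is bounded with all its derivatives in these variables, and Taylor's formula gives $\rho_\pm$. Finally, differentiating $|\nabla\psi_\pm|^2=1$ twice in $E$ yields $\partial_u\partial_E^2\psi_\pm=-|\nabla z|^2$ at $E=a$, and $|\nabla z|\sim1/r$.
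\end{proof}

We rescale as in \cite{ILP}, with $\lambda=a^{3/2}/h$ and a second parameter $M=\sqrt{b/a}$:
\begin{equation}\label{scale}
\begin{gathered}
E=a(1+\xi),\qquad \mu=a^{3/2}\tau\sim\lambda,\qquad\nu=\mu\xi,\\
S=\frac{u-t}{a^{3/2}},\qquad Z=\frac z{\sqrt a},\qquad V=\frac u{\sqrt b}.
\end{gathered}
\end{equation}
Regarding the last argument of $\rho_\pm$ as a function of $\xi$, we get
\begin{equation}\label{phase}
\tau(\psi_\pm-t)=\mu\big(S+\xi Z+M^{-1}\xi^2\rho_\pm(V,Z/M,\xi)\big).
\end{equation}
By \eqref{L}, for $|\xi|\leq 1/2$ the factor $e^{iL(\omega)}$ is the product of a symbol and $e^{i\mu\ell(\xi)}$, where
\[
\ell(\xi)=\tfrac43(1+\xi)^{3/2}.
\]

\subsection{A reflection formula and the parametrix}\label{sec:param}
Let $G'$ be of the form \eqref{G}, with symbols compactly supported in $X'$ and supported in $|E|\leq E_0/2$. Define $G'_\pm$ and $W'$ as before; these will be evaluated at the source point $X'$. From \eqref{W},
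\begin{equation}\label{three}
W\,\overline{W'}=G\,\overline{G'}+m_+(\omega)\,G_+\overline{G'_-}+m_-(\omega)\,G_-\overline{G'_+}.
\end{equation}
Inside a convex domain all powers of $e^{iL}$ occur; here only three do. Set $K=K_++K_-$, where
\begin{equation}\label{K}
K_\pm(t,X,X')=\frac1{(2\pi)^3}\iint e^{-i\tau t}m_\pm(\omega)\,G_\pm\overline{G'_\mp}\,\chi(h\tau)\tau^2\,dE\,d\tau .
\end{equation}

Fix a small $\eps>0$ and let $a_0=h^{2/3-\eps}$. By \eqref{airyreal}, $W-G$ and $W'-G'$ are negligible for $E\leq-a_0$, so these values of $E$ do not contribute to the sum $K$. We split the remaining ones by a partition of unity into a \emph{low piece}, supported in $|E|\leq2a_0$, for which we set $a=a_0$, and $O(|\log h|)$ \emph{regular pieces}, supported in $|E-a|\leq ca$ with $a\geq a_0$. Here $c$ is a small constant. We then localize smoothly to $\zeta(X,a)\in[b/2,2b]$ and $\zeta(X',a)\in[b'/2,2b']$, where $b/a,b'/a\in\{1,2,4,\dots\}$.

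At the source we use $S'=u_\mp(X')/a^{3/2}$, $Z'=z_\mp(X')/\sqrt a$ and $M'=\sqrt{b'/a}$. Note that $\tau\,dE\,d\tau=a^{-2}d\mu\,d\nu$. By Lemma \ref{taylor}, a regular piece of $K_\pm$ is a sum over $j\in\{0,1\}$ of kernels
\begin{equation}\label{piece}
(bb')^{-1/4}a^{-2}\iint e^{i\mu\Psi}\,\sigma\Big(V,\frac ZM,\frac\mu\lambda,\xi\Big)\sigma'\Big(S',Z',\frac\mu\lambda,\xi\Big)\,d\mu\,d\nu,
\end{equation}
with
\begin{equation}\label{Psi}
\Psi=S-S'+\xi(Z-Z')+\frac{\xi^2}M\rho\Big(V,\frac ZM,\xi\Big)-\xi^2\rho'(S',Z',\xi)\mp j\ell(\xi).
\end{equation}
Here $\rho=\rho_\pm$ and $\rho'=M'^{-1}\rho_\mp(aS'/M',Z'/M',\xi)$, extended by cut-offs away from the supports of $\sigma,\sigma'$. Uniformly in all parameters:
\begin{itemize}
\item[(H1)] $\rho,\rho',\sigma,\sigma'$ are bounded with all their derivatives, and $\sigma,\sigma'$ are supported in $\mu\sim\lambda$, $|\xi|\leq c$;
\item[(H2)] on the support of $\sigma$ one has $|\partial_V\rho|\sim1$ and, by \eqref{ray}, $|V-V_0(Z/M)|\lesssim1$ for a Lipschitz function $V_0$.
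\end{itemize}

For the low piece $\lambda=h^{-3\eps/2}$, and we keep only the linear part of the phase. This piece has the form
\begin{equation}\label{low}
(bb')^{-1/4}a^{-2}\iint_{\mu\sim\lambda,\ |\nu|\lesssim\lambda}e^{i\mu(S-S')+i\nu(Z-Z')}\sigma_0\,d\mu\,d\nu,\qquad|\partial_{\mu,\nu}^k\sigma_0|\lesssim h^{-C\eps(1+|k|)}.
\end{equation}
Indeed, Lemma \ref{taylor} applies when $b\geq3a/c$. When $b\lesssim a$, the function $\theta-u-(E-a)z$ and its $\xi$-derivatives are $O(a^{3/2})$, and the Airy factors have arguments $O(\lambda^{2/3})$ and are controlled by \eqref{airyreal}. The same remarks apply at $X'$.

The reflected terms do not affect the Cauchy data, unless the source is within about one wavelength of the boundary. We prove this in the Appendix.

\begin{lemma}\label{vanish}
If $E_0$ is small enough, $K$ and $\partial_tK$ are negligible at $t=0$ for $X,X'\in\cU$ with $x'\geq h^{1-\eps}$.
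\end{lemma}

We call \emph{standard operator at frequency $R$} an operator
\begin{equation}\label{FIO}
\mathcal Ff(X,t)=\int_{\R^2}e^{i\phi(X,t,\eta)}\sigma(X,t,\eta/R)\hat f(\eta)\,d\eta,
\end{equation}
where $\sigma\in C_0^\infty(\R^3\times(\R^2\setminus0))$, the phase $\phi$ is real, smooth and homogeneous of degree one in $\eta$, and the cinematic curvature condition holds on the support of $\sigma$. This means that $\det\partial_X\partial_\eta\phi\neq0$, and that each cone $\eta\mapsto\nabla_{X,t}\phi(X,t,\eta)$ has one nonvanishing principal curvature.

\begin{prop}\label{param}
Let $|t|\leq T$, $\chi\in C_0^\infty((0,\infty))$, and let $f$ be supported in $\{x\geq h^{1-\eps}\}$ and in a fixed bounded set. Up to $O(h^\infty)\|f\|_{L^2}$ in $L^2\cap L^\infty$, $U(t)\chi_hf$ is a finite sum of terms of two kinds, each acting on a spatial cut-off of $f$:
\begin{itemize}
\item standard operators at frequency $1/h$;
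\item operators with kernel $K$, for either orientation of $\partial\Theta$, cut off to $\cU$ and summed over finitely many sheets.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $f$ is supported in a small disc $D$. Write $\chi_h$ as a superposition of the operators $\cos(s\sqrt{-\Delta})$ and use finite speed of propagation. This shows that the Cauchy data of $U(t)\chi_hf$ agree, up to negligible terms, with those of the corresponding wave in $\R^2$. That wave is a finite sum of
\[
F(t,X)=\frac1{(2\pi)^2}\iint e^{i\tau(X\cdot e(\varphi)-t)}\varpi(\varphi)\chi(h\tau)\hat f(\tau e(\varphi))\,\tau\,d\tau\,d\varphi,
\]
with $\varpi$ supported in a small arc. The Cauchy data of $F$ are negligible at distance $h^{1-\eps}/2$ from the support of $f$, and we lift them to one sheet of the cover. Choose $\cU$ to contain all points within distance $3T+10$ of $D$. By local energy estimates, it suffices to find a function on $[-T,T]\times\cU$ which has these Cauchy data and solves \eqref{WE}, up to negligible errors. Consider the lines meeting $D$ with direction in the support of $\varpi$. By compactness, if the discs and arcs are small enough, one of three cases occurs.

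\emph{The lines stay away from $\Theta$.} We take $F$, cut off near these lines.

\emph{The lines are close to one which crosses $\partial\Theta$ transversally.} Let $X_*$ be the crossing point nearest to $D$, and choose the sign so that $\pm e(\varphi)$ points into $\Theta$ there. Geometrical optics gives a reflected wave $e^{i\phi(X,\eta)}\sigma$, $\eta=\tau e(\varphi)$, equal to $e^{iX\cdot\eta}$ on $\partial\Theta$ near $X_*$. By convexity it has no caustic along the reflected half-line. If $Y\in\partial\Theta$ is the foot of the reflected ray through $X$, then
\[
\phi=Y\cdot\eta\pm|\eta||X-Y|,\qquad\nabla_\eta\phi=Y\pm|X-Y|e(\varphi).
\]
We cut off $F$ near the half-line from $X_*$ that lies on the side of $D$, and subtract the corresponding superposition of reflected waves, cut off near the reflected half-line. Both are standard operators: $X\mapsto\nabla_\eta\phi$ is a local diffeomorphism, and the cones are light cones.

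It remains to see that the reflected term has negligible Cauchy data. Put $\delta=x+x'+|X-X'|$. When $X$ and $X'$ are both near $X_*$, the point $\nabla_\eta\phi$ lies inside $\Theta$ at depth $\sim x$ and is within $O(x)$ of $X$, so $|\nabla_\eta\phi-X'|\gtrsim\delta$. Otherwise $\pm e(\varphi)\cdot(\nabla_\eta\phi-X')\gtrsim1$. The phase $\phi-X'\cdot\eta$ vanishes identically in $\eta$ when $\delta=0$, so its $\eta$-derivatives on $|\eta|\sim1$ are $O(\delta)$. Each integration by parts in $\eta$ therefore gains $h/\delta\leq h^\eps$.

\emph{The lines are close to a tangent line.} After a symmetry of the plane, we may assume that they have parameters $(\varphi,E)$ with $|E|<E_0/4$ and $|\varphi-y'|<2$. Let $G'$ be given by Lemma \ref{modes}(ii) with amplitude $\alpha'(X',\varphi',\tau)\chi_1(E)$, where $\chi_1=1$ on $|E|\leq E_0/3$ and $\chi_1=0$ on $|E|\geq E_0/2$. In $\int G\overline{G'}\,dE$, apply stationary phase in $(\varphi',E)$ to $\Phi(X,\varphi,E)-\Phi(X',\varphi',E)$. The only critical point is given by $\varphi'=\varphi$ and $q(\varphi,E)=X'\cdot n(\varphi)$. The Hessian has determinant $-(\partial_Eq)^2$, and the critical value is $(X-X')\cdot e(\varphi)$. As $\tilde\alpha$ is elliptic, we can choose the terms of $\alpha'$ one after the other so that, for $X'\in D$,
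\[
\frac\tau{2\pi}\int G\,\overline{G'}\,dE=\int e^{i\tau(X-X')\cdot e(\varphi)}\chi_0(\varphi-y)\varpi(\varphi)\,d\varphi+O(h^\infty).
\]
Now take the operator with kernel $(2\pi)^{-3}\iint e^{-i\tau t}W\overline{W'}\chi(h\tau)\tau^2dE\,d\tau$. It solves the equation and the boundary condition by Lemma \ref{quasi}. The first term in \eqref{three} gives $F$ with the extra factor $\chi_0(\varphi-y)$ in the integrand, which is a standard operator. At $t=0$ this factor selects the chosen sheet, because it equals $1$ near $X'$ and vanishes for $|y-y'|\geq5$. The other two terms give $K$, whose Cauchy data are negligible by Lemma \ref{vanish}.
\end{proof}

\section{Counterexamples}

The condition $\beta\geq\frac12-\frac2p$ is necessary in $\R^2$, by the focusing example of \cite{So}. That example can be placed in a small ball and a short time interval, so by finite speed of propagation the condition is necessary in $\Omega$. We have to prove that $\beta\geq\frac14(\frac12-\frac1p)$. The next lemma allows us to work with approximate solutions. We write $\Box=\partial_t^2-\Delta$.

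\begin{lemma}\label{approx}
Let $\Omega\subset\R^d$ be a smooth domain, $I\Subset I'$ bounded open intervals, and $\chi_1\in C_0^\infty((0,\infty))$ with $\chi\chi_1=\chi_1$. Let $w\in C^\infty(\R\times\overline\Omega)$ vanish on the boundary and for $X$ outside a fixed compact set. Assume that its derivatives are bounded by powers of $1/h$, and that $\chi_1(-hD_t)w=w$. Then for $t,t'\in I$,
\[
\|w(t)-U(t-t')\chi_hw(t')\|_{L^2}\lesssim h\|\Box w\|_{L^1(I',L^2)}+O(h^\infty).
\]
\end{lemma}

\begin{proof}
By the energy estimate, $\partial_tw=U(t)f_++U(-t)f_-+O(\|\Box w\|_{L^1L^2})$ in $L^2$ on $I'$, for some $f_\pm$. Multiply by a cut-off supported in $I'$ and equal to $1$ near $\overline I$, and apply $\chi_2(-hD_t)$, where $\chi_2(s)=ih\chi_1(s)/s$. On $I$ this gives
\[
w(t)=U(t)\chi_2(h\sqrt{-\Delta})f_++O(h\|\Box w\|_{L^1L^2})+O(h^\infty).
\]
Use this at $t$ and $t'$, together with $\chi\chi_2=\chi_2$.
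\end{proof}

\subsection{Choosing the wave packet}
Fix $0<t_0\leq T/3$ and set
\[
a=h^{1/2},\qquad\lambda=a^{3/2}/h=h^{-1/4}.
\]
With this choice $\lambda\sim M$ when $b\sim1$. The last term in \eqref{phase} then does not oscillate at unit distance from the obstacle, whereas the reflection phase has size $\lambda$. Let $\varkappa\geq0$ be smooth, with $\varkappa(1)=1$ and support in a small neighborhood of $1$, depending on $t_0$ and $\chi$. Define
\[
w(t,X)=\iint e^{-i\tau t}e^{iL(\omega)}\,W\,\varkappa(h\tau)\varkappa(E/a)\,dE\,d\tau .
\]
The factor $e^{iL}$ cancels the phase created by the reflection: $e^{iL}W=G_++e^{iL}G_-$. Accordingly $w=w_++w_-$, and by Lemma \ref{taylor}, with $\eta=h\tau$,
\begin{equation}\label{wpm}
w_\pm=b^{-1/4}\iint e^{i\lambda\eta\Psi_\pm}\tilde\sigma_\pm\,d\eta\,d\xi,
\end{equation}
where $\tilde\sigma_\pm$ are uniformly smooth and compactly supported in $(\eta,\xi)$, and
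\[
\Psi_+=S+\xi Z+M^{-1}\xi^2\rho_+,\qquad\Psi_-=S+\xi Z+\ell(\xi)+M^{-1}\xi^2\rho_- .
\]
In $w_\pm$, the variables $S,Z$ are those attached to $(u_\pm,z_\pm)$.

By non-stationary phase, $w_\pm$ is negligible unless $|S|+|Z|\lesssim1$. By \eqref{ray} this implies
\begin{equation}\label{loc}
|\varphi|\lesssim\sqrt a,\qquad t=\pm r+O(\sqrt a).
\end{equation}
For $|t|\leq5t_0$, in Cartesian coordinates, $w$ is thus negligible outside
\begin{equation}\label{N}
\{|X_1|\leq6t_0,\ |X_2|\leq C\sqrt a\,|X_1|+Ca\}.
\end{equation}
We multiply $w$ by a spatial cut-off to a slightly larger set of this form, regard it as a function on $\Omega$, and subtract an extension of its negligible boundary value. These operations do not change its time frequencies. By Lemmas \ref{quasi} and \ref{approx},
\begin{equation}\label{true}
w(t)=U(t+t_0)\chi_hw(-t_0)+O_{L^2}(h^\infty),\qquad|t|\leq4t_0.
\end{equation}

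\subsection{$L^p$ norm of the initial data}
At $t=-t_0$, \eqref{loc} shows that $w_+$ is negligible and that $w_-$ lives where $b\sim1$ and $|Z|\lesssim1$. We move $e^{i\lambda\eta M^{-1}\xi^2\rho_-}$ into the symbol. Since $\ell''\sim1$, stationary phase in $\xi$ followed by integration by parts in $\eta$ gives
\[
|w(-t_0,X)|\lesssim\lambda^{-1/2}\big\langle\lambda(S+\ell^*(Z))\big\rangle^{-2}+O(h^\infty),
\]
where $\ell^*(Z)$ is the critical value of $\xi Z+\ell(\xi)$; if there is no critical point near the support, $w$ is negligible. By \eqref{jac}, $dX\sim a^2dS\,dZ=h^{3/2}\lambda^2dS\,dZ$. Therefore
\begin{equation}\label{in}
\|w(-t_0)\|_{L^p}\lesssim\lambda^{-(\frac12-\frac1p)}h^{\frac3{2p}}.
\end{equation}
In particular, by \eqref{true}, $\|w(t)\|_{L^2}\lesssim h^{3/4}$ for $|t|\leq4t_0$.

\subsection{The reflected wave}
For $t_0\leq t\leq2t_0$ it is $w_-$ that is negligible, and again $b\sim1$. Consider the set
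\[
\mathcal R_t=\{X:\ |S|+|Z|\leq c_1/\lambda\},\qquad|\mathcal R_t|\sim h^{3/2}.
\]
If $c_1$ and the support of $\varkappa$ are small, then $|\lambda\eta\Psi_+|\leq1/10$ on $\mathcal R_t$. By stationary phase in Lemma \ref{modes}, $\tilde\sigma_+$ equals $\varkappa(\eta)\varkappa(1+\xi)e^{-i\pi/4}$ times a positive function of size one, up to $O(h)$. So there is no cancellation in \eqref{wpm}, and
\begin{equation}\label{out}
|w(t,X)|\gtrsim1\qquad\text{for }X\in\mathcal R_t,\quad t_0\leq t\leq2t_0 .
\end{equation}
Let $f=w(-t_0)$. By \eqref{true}, \eqref{out} and H\"older's inequality on $\mathcal R_t$, we have $\|U(t)\chi_hf\|_{L^p}\gtrsim h^{3/(2p)}$ for all $t\in[2t_0,3t_0]$. With \eqref{in}, estimate \eqref{LS} forces $\lambda^{\frac12-\frac1p}\lesssim h^{-\beta}$. As $\lambda=h^{-1/4}$, Theorem \ref{thm1} follows.\qed

\subsection{Higher dimensions}
We prove Theorem \ref{thm3} by multiplying $w$ by a bump of width about $h^{1/2}$ in the remaining directions, a device used in \cite{Iv2,ILP}.

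A smooth connected domain with nonnegative second fundamental form is convex. So $\partial\Omega$ has a point with a negative principal curvature. In suitable Cartesian coordinates $(X_1,X_2,X'')$ centered there, $\Omega$ is locally $\{X_2<F(X_1,X'')\}$, with
\[
F(0)=0,\quad\nabla F(0)=0,\quad\partial_1^2F(0)>0,\quad\partial_1\nabla_{X''}F(0)=0.
\]
Complete a small arc of $X_2=F(X_1,0)$ to the boundary of an obstacle $\Theta$, and let $w$ be the wave above, with $t_0$ small. Let $\phi\in C_0^\infty(\R^{d-2})$ equal $1$ on the unit ball, and let $R$ be a large constant. Set
\begin{gather*}
\tilde w=w(t,X_1,X_2-H)\,\phi\Big(\frac{X''}{R\sqrt h}\Big),\\
H=\chi_0\Big(\frac{X_1}{C_1\sqrt a}\Big)\big(F(X_1,X'')-F(X_1,0)\big).
\end{gather*}
We have $F(X_1,X'')-F(X_1,0)=O(|X''|^2+X_1^2|X''|)$. If $C_1$ is large, then on the part of \eqref{N} where $|X_1|\geq C_1\sqrt a$ one has $F(X_1,0)-X_2\gtrsim X_1^2$, which is much larger than this difference. There $w$ vanishes near the boundary, and we extend it by zero. So $\tilde w$ is smooth on $\overline\Omega$ and vanishes on $\partial\Omega$.

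Put $\mathcal V=h^{3/2}(R\sqrt h)^{d-2}$. The term of $\Box\tilde w$ in which both derivatives fall on $\phi$ is $O(R^{-2}h^{-1}\mathcal V^{1/2})$ in $L^2$. All other non-negligible terms contain a derivative of $H$. They live where $|X_1|+|t|\lesssim\sqrt a$, $|X_2|\lesssim a$ and $b\sim a$. There, with constants depending on $R$,
\[
\partial_1H=O(h^{3/4}),\qquad\nabla_{X''}H=O(h^{1/2}),\qquad\nabla^2H=O(1).
\]
In this region, derivatives of $w_\pm$ are integrals of the form \eqref{wpm}, with a factor $h^{-1}$ for each $\partial_1$ and a factor $h^{-3/4}$ for each $\partial_2$, since $\partial_2\psi_\pm=\sin\varphi=O(\sqrt a)$. Each term containing a derivative of $H$ thus carries a factor $O(h^{-1})$; the largest is $\partial_1H\,\partial_1\partial_2w$.

After integration by parts in $\eta$, an integral of the form \eqref{wpm} is bounded by $a^{-1/4}\int\langle\lambda\Psi_\pm\rangle^{-2}d\xi$. Its $L^2_t$ norm is then $O(a^{-1/4}h^{1/2})$. The region has area $O(a^{3/2})$ in $(X_1,X_2)$ and duration $O(\sqrt a)$, so the $L^1_tL^2_{X_1,X_2}$ norm is $O(a^{3/4}h^{1/2})=O(h^{1/8}h^{3/4})$. Altogether,
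\[
h\|\Box\tilde w\|_{L^1([-4t_0,4t_0],L^2)}\lesssim(R^{-2}+C_Rh^{1/8})\,\mathcal V^{1/2}.
\]

Let $f=\tilde w(-t_0)$. By \eqref{in}, $\|f\|_{L^p}\lesssim\lambda^{-(\frac12-\frac1p)}\mathcal V^{1/p}$. By \eqref{out}, for $t_0\leq t\leq2t_0$ we have $|\tilde w(t)|\gtrsim1$ on a set of volume $\sim\mathcal V$, with constants independent of $R$. Take $R$ large and then $h$ small. Lemma \ref{approx} shows that $U(t+t_0)\chi_hf$ has $L^2$ norm $\gtrsim\mathcal V^{1/2}$ on this set, hence $L^p$ norm $\gtrsim\mathcal V^{1/p}$. Again $\lambda^{\frac12-\frac1p}\lesssim h^{-\beta}$, and Theorem \ref{thm3} is proved.\qed

\section{Local smoothing estimates}

We return to $\Omega=\R^2\setminus\Theta$. We use the following result of Gao, Liu, Miao and Xi, which extends that of \cite{GWZ}.

\begin{thm}[{\cite[Theorem 1.4]{GLMX}}]\label{black}
For every $\eps>0$, a standard operator \eqref{FIO} at frequency $R\geq1$ satisfies $\|\mathcal Ff\|_{L^4(\R^3)}\leq C_\eps R^\eps\|f\|_{L^4(\R^2)}$.
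\end{thm}

The proof in \cite{GLMX} treats classes of phases and amplitudes subject to quantitative bounds (see Section 2.2 there). Thus $C_\eps$ is uniform when $\phi,\sigma$ are bounded in $C^\infty$, the supports stay in a fixed compact set, and the determinant and curvature are bounded away from zero.

A standard operator also has norm $O(R^{1/2})$ on $L^\infty$, by \cite{SSS}. By interpolation, its $L^p$ norm for $p\geq4$ is $O(R^{\kappa+\eps})$, where
\[
\kappa=\frac12-\frac2p\geq0 .
\]

\subsection{An operator with two frequencies}

\begin{prop}\label{model}
Let $\lambda,M\geq1$, let $\Psi$ be given by \eqref{Psi}, and assume {\rm(H1)} and {\rm(H2)} with $c$ small. Set
\[
\cT f(S,Z,V)=\int e^{i\mu\Psi}\sigma\sigma'f(S',Z')\,dS'dZ'd\mu\,d\nu .
\]
Then for $4\leq p\leq\infty$ and $\eps>0$,
\[
\|\cT f\|_{L^p(\R^3)}\lesssim\lambda^{\kappa+\eps}\min(\lambda,M)^{1/p}\|f\|_{L^p(\R^2)} .
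\]
\end{prop}

\begin{proof}
By interpolation it is enough to treat $p=\infty$ and $p=4$.

For $p=\infty$ we follow \cite{SSS}. Split the range of $\xi$ into $O(\lambda^{1/2})$ intervals of length $\lambda^{-1/2}$. Integration by parts bounds the kernel for the interval centered at $\xi_0$ by
\[
C\lambda^{3/2}\big(1+\lambda|\Psi(\xi_0)|+\lambda^{1/2}|\partial_\xi\Psi(\xi_0)|\big)^{-3}.
\]
The map $(S',Z')\mapsto(\Psi,\partial_\xi\Psi)(\xi_0)$ has differential $-I+O(c)$. Each of these kernels therefore has integral $O(1)$ in $(S',Z')$, and the norm is $O(\lambda^{1/2})$.

For $p=4$, introduce a parameter $s\in[0,1]$ and factor $\cT=(2\pi)^{-2}\cT_1^s\cT_2^s$, where
\begin{align*}
\cT_2^sf(S,Z)&=\int e^{i\mu(S-S'+\xi(Z-Z')+s\xi^2-\xi^2\rho'\mp j\ell)}\sigma'f\,dS'dZ'd\mu\,d\nu,\\
\cT_1^sg(S,Z,V)&=\int e^{i\mu(S+\xi Z+M^{-1}\xi^2\rho-s\xi^2)}\sigma\,\hat g(\mu,\nu)\,d\mu\,d\nu .
\end{align*}
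With $M_0=\min(\lambda,M)$, we claim that
\begin{gather}
\int_0^1\|\cT_2^sf\|_{L^4}^4\,ds\lesssim\lambda^\eps\|f\|_{L^4}^4,\label{T2}\\
\|\cT_1^sg\|_{L^4(\R^3)}^4\lesssim\lambda^\eps\|g\|^4_{L^4}\qquad\text{for }0\leq s\leq1/M_0.\label{T1}
\end{gather}
Given $f$, \eqref{T2} provides an $s\in[0,1/M_0]$ with $\|\cT_2^sf\|_{L^4}^4\lesssim M_0\lambda^\eps\|f\|_{L^4}^4$. For this $s$, \eqref{T1} finishes the proof.

\emph{Proof of \eqref{T2}.} Write $Y=(S,Z)$, $Y'=(S',Z')$ and $\eta=(\mu,\nu)$. The kernel is $O((\lambda|Y-Y'|)^{-N})$ for $|Y-Y'|\geq C$, so we may localize $Y$ and $Y'$ to one ball of bounded radius. Write $f(Y')=(2\pi)^{-2}\int e^{iY'\cdot\eta'}\hat f(\eta')d\eta'$, and apply stationary phase in $(Y',\eta/\lambda)$ with large parameter $\lambda$. Because $\rho'$ comes with the factor $\xi^2$, the Hessian has the block form
\[
\begin{pmatrix}O(c^2)&-I+O(c)\\-I+O(c)&O(1)\end{pmatrix}
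\]
on a convex set containing the support. For $c$ small there is thus at most one critical point, it is uniformly nondegenerate, and $\partial\eta/\partial\eta'=I+O(c)$ there. Up to a uniformly smoothing remainder, we obtain an operator of the form \eqref{FIO} at frequency $\lambda$, with $s$ as time. Its phase satisfies $\nabla_{Y,s}\phi=(\mu,\nu,\nu^2/\mu)$, evaluated at the critical point. Both conditions for a standard operator hold uniformly, and Theorem \ref{black} applies.

\emph{Proof of \eqref{T1}.} If $M\geq\lambda$, then $e^{i\mu\xi^2(\rho/M-s)}$ is a symbol. The kernel of $\cT_1^s$ is $O(\lambda^2\langle\lambda(Y-Y')\rangle^{-3})$, and for each $Z$ the variable $V$ ranges over an interval of bounded length. This gives \eqref{T1}.

If $M\leq\lambda$, dilate by $M$ on both sides: $\tilde S=MS$, $\tilde Z=MZ$, $\tilde\mu=\mu/M$. This does not change the operator norm. The phase becomes
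\[
\phi=\tilde\mu\Big(\tilde S+\xi\tilde Z+\xi^2\big(\rho(V,\tilde Z/M^2,\xi)-Ms\big)\Big),\qquad\tilde\mu\sim\lambda/M,\quad 0\leq Ms\leq1.
\]
As before, the kernel decays rapidly beyond a bounded distance, so we may localize $(\tilde S,\tilde Z)$ to a unit square. By (H2), $V$ then stays in an interval of bounded length. The mixed Hessian is $I+O(c)$, and
\[
\nabla_{\tilde S,\tilde Z,V}\,\phi=\tilde\mu\,\big(1,\ \xi+M^{-2}\xi^2\partial_2\rho,\ \xi^2\partial_V\rho\big).
\]
Since $|\partial_V\rho|\sim1$, this cone has curvature bounded below for $|\xi|\leq c$. Theorem \ref{black} applies at frequency $\lambda/M$, with $V$ as time.
\end{proof}

\subsection{Summing the reflected waves}

\begin{prop}\label{Kbound}
For $4\leq p\leq\infty$, the operator with kernel $K$ maps $L^p(\cU)$ to $L^p([-T,T]\times\cU)$ with norm $O(h^{-\beta(p)-C\eps})$.
\end{prop}

\begin{proof}
There are $O(|\log h|^3)$ pieces, so it suffices to bound each of them. By \eqref{jac} and \eqref{scale},
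\[
dt\,dX\sim a^2b\,dS\,dZ\,dV,\qquad dX'\sim a^2\sqrt{b'}\,dS'dZ' .
\]
The norm of the operator with kernel \eqref{piece} is thus at most a constant times
\[
(b'/b)^{1/4}\,(b/\sqrt{b'})^{1/p}\,\|\cT\|=b'^{\,\frac14-\frac1{2p}}\,b^{-\kappa/2}\|\cT\|\lesssim b^{-\kappa/2}\|\cT\| .
\]
Since $a=b/M^2$ and $b\lesssim1$, we have $\lambda\lesssim\lambda/\sqrt b=b/(hM^3)\lesssim1/(hM^3)$. By Proposition \ref{model}, the norm of a regular piece is bounded by
\begin{equation}\label{opt}
Ch^{-\eps}\Big(\frac1{hM^3}\Big)^{\kappa}\min\Big(\frac1{hM^3},M\Big)^{1/p}.
\end{equation}
This expression is a monomial in $M$ for $1\leq M\leq h^{-1/4}$, and decreases for larger $M$. Apart from the factor $Ch^{-\eps}$, it equals $h^{-\kappa}$ at $M=1$ and $h^{-\frac14(\kappa+\frac1p)}=h^{-\frac14(\frac12-\frac1p)}$ at $M=h^{-1/4}$. These are the two exponents in \eqref{betap}.

For a low piece, the integral in \eqref{low} is $O(h^{-C\eps}\langle|S-S'|+|Z-Z'|\rangle^{-3})$. The same change of variables gives a norm $O(h^{-C\eps}b^{-\kappa/2})=O(h^{-C\eps-\kappa/3})$.
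\end{proof}

\begin{rmq}
The case $M=h^{-1/4}$, $b\sim b'\sim1$ in \eqref{opt} corresponds to $a\sim h^{1/2}$, which is the wave packet of Section 3.
\end{rmq}

\subsection{Proof of Theorem \ref{thm2}}
The case $p=2$ is conservation of the $L^2$ norm, and $\beta(p)$ is affine in $1/p$ for $2\leq p\leq4$. So we may assume $p\geq4$. By finite speed of propagation, the kernel of $U(t)\chi_h$, $|t|\leq T$, is $O(h^N|X-X'|^{-N})$ for $|X-X'|\geq T+1$. We may therefore assume that $f$ is supported in a unit disc. If this disc is at distance more than $T+2$ from $\Theta$, the wave is free up to a negligible term, and the Euclidean estimate applies.

Otherwise $f$ is supported in a fixed bounded set. If moreover $f$ is supported in $\{x\geq h^{1-\eps}\}$, Propositions \ref{param} and \ref{Kbound} give \eqref{LS} with $\beta=\beta(p)+C\eps$, for any cut-off $\chi$ and any bounded time interval. The next lemma, proved in the Appendix, removes this last restriction. Since $\eps$ is arbitrary, Theorem \ref{thm2} follows.\qed

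\begin{lemma}\label{strip}
Let $p\geq2$, $\beta\geq0$, and let $\eps>0$ be small. Assume that \eqref{LS} holds on the interval $[-1,T+1]$, for every $\chi\in C_0^\infty((0,\infty))$, for data supported in $\{x\geq h^{1-\eps}\}$ and in any fixed bounded set. Then it holds on $[0,T]$, with exponent $\beta+12\eps$, for all data supported in a fixed bounded set.
\end{lemma}

\appendix
\section{Complements on the parametrix}

\subsection{Proof of Lemma \ref{modes}}
We use a theorem of Glutsyuk \cite[\S1.1]{Gl}, whose local version is due to Melrose \cite{Me}: \emph{on the universal cover of an inner collar of $\partial\Theta$, a one-sided neighborhood of the boundary carries a foliation by caustics of the billiard in $\Theta$, which is $C^\infty$ up to the boundary and has the boundary as a leaf.} Being a caustic means that the two nearby tangent lines to the leaf from a boundary point make equal angles with $\partial\Theta$.

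Over a compact range of $\varphi$, the leaves close to the boundary are strictly convex. Let $E\geq0$ be a transversal parameter, and let $\{X\cdot n(\varphi)=q(\varphi,E)\}$ be the tangent lines to the leaf $E$. Extending $q$ smoothly to $E<0$, we have \eqref{q} for small $E$.

\emph{Proof of (i) and (ii).} At $E=0$, the critical points of $\Phi$ are the directions of the two tangent lines to $\Theta$ through $X$. They satisfy $|\varphi-y|<\pi/2$ and are nondegenerate for $x>0$. Near $x=E=0$ and $\varphi=y$, to leading order,
\[
\partial_\varphi\Phi=\tfrac12|\gamma'(y)|(\varphi-y)^2-x-E\,\partial_Eq+\cdots .
\]
There the theorem of Chester, Friedman and Ursell (\cite{CFU}, \cite[Theorems 7.5.13 and 7.7.18]{Ho}) gives a local change of variable $\varphi=\varphi(\varsigma;X,E)$, with $J=\partial_\varsigma\varphi>0$, such that $\Phi=\theta+\varsigma^3/3-\varsigma\zeta$. It also gives the expansion \eqref{G}. One has $\partial_x\zeta>0$ and $\partial_E\zeta>0$. Away from the boundary, \eqref{G} is ordinary stationary phase.

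Where $\zeta>0$, the functions $\theta,\zeta$ and the coefficients of $g_0,g_1$ are determined by the two stationary phase expansions. Two local choices thus differ by functions supported in $\zeta\leq0$ and flat at $\zeta=0$. Since $A$ decays exponentially on the negative axis, such a difference changes $G$ by a negligible term. We may therefore patch the local choices with a partition of unity.

Let $x=0$ and $E>0$, and let $\varphi_\pm$ be the critical points $\varsigma=\pm\sqrt\zeta$. The $y$-derivatives of the critical values are $|\gamma'(y)|\cos(\varphi_\pm-y)$, and they agree by the caustic property. So $\zeta(0,y,E)$ does not depend on $y$ for $E\geq0$, and after reparametrizing it equals $E$. For $E<0$, the function $\zeta(0,y,E)-E$ is flat at $E=0$. We subtract from $\zeta$ its product with $\chi_0(Cx/E)$. For $C$ large this is a flat change supported in $\zeta\leq E/2$, and it gives $\zeta|_{x=0}=E$ for all $E$. Decreasing $E_0$ if necessary, we obtain (i) and (ii).

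\emph{Proof of (iii).} Write $\tilde\alpha\sim\sum_j\tau^{-j}\alpha_j(\varphi,E)$. On $x=0$, $E>0$, the $j$-th coefficient of $g_1$ is a nonzero constant times
\[
E^{-1/2}\big(\alpha_j(\varphi_+)J_+-\alpha_j(\varphi_-)J_-\big),
\]
plus a smooth function of $(y,E)$ which depends only on $\alpha_0,\dots,\alpha_{j-1}$ and is zero for $j=0$. Here $J_\pm=(2\sqrt E/|\partial_\varphi^2\Phi(\varphi_\pm)|)^{1/2}$ are the values of $J$ at $\varsigma=\pm\sqrt E$. Put $\alpha_0=e^{v_0}$ and $\alpha_j=\alpha_0v_j$ for $j\geq1$. Smooth even functions of $\sqrt E$ are smooth in $E$. So the vanishing of the successive coefficients reduces to equations
\[
v(\varphi_+,E)-v(\varphi_-,E)=\sqrt E\,k(y,E),
\]
with $k$ smooth on $E\geq0$. Take $z=-\partial_E\Phi=\int_0^\varphi\partial_Eq$ as a variable in place of $\varphi$. At the critical points $z=-\partial_E\theta(0,y,E)\pm\sqrt E$, and $y\mapsto-\partial_E\theta(0,y,E)$ has positive derivative for small $E$. The equation becomes
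\[
v(z+\sqrt E,E)-v(z-\sqrt E,E)=\sqrt E\,k(z,E)
\]
on a compact interval in $z$. Its left side expands as $\sqrt E(2\partial_zv+\frac E3\partial_z^3v+\cdots)$. We solve for the Taylor series of $v$ at $E=0$ by successive integrations in $z$. Borel's lemma then reduces us to the case where $k$ is flat at $E=0$, and we may take $k$ compactly supported in $z$. In that case a solution is
\[
v(z,E)=\sqrt E\,\sum_{j\geq0}k\big(z-(2j+1)\sqrt E,E\big).
\]
For bounded $z$, only $j\lesssim E^{-1/2}$ contribute, so $v$ is smooth and flat at $E=0$. We extend each $v_j$ smoothly to $E<0$.\qed

\subsection{Proof of Lemma \ref{vanish}}
Derivatives in $t$, $X$ and $X'$ produce integrals of the same type, multiplied by powers of $1/h$, so we only consider $K$. Let $c_0$ be a small constant, chosen before $E_0$.

Suppose first that $x+x'+|y-y'|\geq c_0$. Use the pieces of \S\ref{sec:param}. In \eqref{ray} one has $x+|y-\varphi|\lesssim r$, and the signs at $X$ and $X'$ are opposite. Hence
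\[
|u_\pm(X)-u_\mp(X')|+|z_\pm(X)-z_\mp(X')|\gtrsim r+r'+|\varphi-\varphi'|\gtrsim c_0 .
\]
At $t=0$ this gives $|S-S'|+|Z-Z'|\gtrsim c_0a^{-1/2}$. If $E_0$ is small, this dominates the bounded terms in \eqref{Psi}. Integration by parts in $(\mu,\nu)$ then shows that \eqref{piece} and \eqref{low} are negligible.

Suppose now that $x+x'+|y-y'|\leq c_0$. We treat $K_+$, as defined in \eqref{K}; for $K_-$ one uses the lower half-plane. Write
\[
\theta(X,E)-\theta(X',E)=(y-y')\vartheta(y,y',E)+x\theta_1(X,E)-x'\theta_1(X',E).
\]
Here $\vartheta>0$, because $\partial_y\theta(0,y,0)=|\gamma'(y)|$. For $E_0$ small we may take $h\tau\vartheta$ and $w=(h\tau)^{2/3}E$ as variables of integration. With the first one fixed, we are left with powers of $h$ times integrals
\[
\int e^{\frac ih(xk(w)-x'k'(w))}g(w)\,m_+\Big(\frac w{h^{2/3}}\Big)A_+^{(j)}\Big(\frac{w+xl(w)}{h^{2/3}}\Big)A_+^{(j')}\Big(\frac{w+x'l'(w)}{h^{2/3}}\Big)dw.
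\]
The four functions $k,k',l,l'$ are smooth and real, with $l,l'\gtrsim1$, and $g$ is smooth and supported in $|w|\lesssim E_0$. Take almost analytic extensions of these five functions, with $g$ still supported in $|w|\lesssim E_0$, and let $v=\operatorname{Im}w\geq0$.

The exponential is bounded by $e^{C(x+x')v/h}$, where $C$ does not depend on $c_0$ or $E_0$. For $0\leq s\leq1$, the point $z=w+sxl(w)$ satisfies $\operatorname{Im}z\geq v/2$ and $|z|\lesssim E_0+c_0$. Since $\operatorname{Im}z^{1/2}\geq\operatorname{Im}z/(2|z|^{1/2})$ and $\operatorname{Im}l=O(v)$,
\[
\frac23\operatorname{Im}\big((w+xl)^{3/2}-w^{3/2}\big)=x\int_0^1\operatorname{Im}\big(l\,z^{1/2}\big)ds\geq xv\Big(\frac1{C\sqrt{E_0+c_0}}-C\Big).
\]
The same holds with $x',l'$. For $c_0$ and $E_0$ small, \eqref{airy} shows that the $\bar\partial$ derivative of the integrand is $O(h^{-C}v^Ne^{-(x+x')v/h})$ for every $N$, with $C$ independent of $N$. By Stokes' formula in the upper half-plane, the integral is
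\[
O\big(h^{-C}(h/(x+x'))^N\big)=O(h^{\eps N-C}).
\]
This proves the lemma.\qed

\subsection{Proof of Lemma \ref{strip}}
Put $\delta=h^{1-\eps}$ and $t_1=h^{1-4\eps}$. Let $\tilde\chi\in C_0^\infty((0,\infty))$ be real and equal to $1$ near the support of $\chi$. We first show that $u=U(t)\tilde\chi_hf$ satisfies
\begin{equation}\label{rellich}
\int_0^1\!\!\int_{x\leq\delta}|u|^2\,dX\,dt\lesssim\delta^3h^{-2}\|f\|_{L^2}^2 .
\end{equation}
The function $v=(|\gamma'(y)|+x)^{1/2}\chi_0(x)u$ solves $\partial_t^2v-\partial_x^2v+P(x)v=F$. Here $P(x)$ is a second order operator in $y$, symmetric for $dy$, and $\|F(t)\|_{L^2}\lesssim h^{-1}\|f\|_{L^2}$. Use the Rellich multiplier $m\partial_xv+\frac12m'v$, with $m=1-e^{-x/\delta}$, and take real parts. As $m$ and $v$ vanish at $x=0$, there are no terms on $\partial\Omega$. The term $\partial_t^2v$ gives a time derivative, and $P$ gives $-\frac12\langle m(\partial_xP)v,v\rangle$. Their contributions, and that of $F$, are $O(h^{-2}\|f\|_{L^2}^2)$. For fixed $(t,y)$, the remaining term is
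\[
\int_0^\infty\Big(m'|\partial_xv|^2-\frac{m'''}4|v|^2\Big)dx=\frac1\delta\int_0^\infty\big|\partial_x(e^{-\frac x{2\delta}}v)\big|^2dx\gtrsim\frac1{\delta^3}\int_0^\delta|v|^2dx.
\]
This proves \eqref{rellich}.

Let $\varrho\geq0$ be a Schwartz function with integral $1$ and compactly supported Fourier transform, and define
\[
Q=\int\varrho(s)\,U(-t_1s)\,\tilde\chi_h\,1_{x<\delta}\,\tilde\chi_h\,U(t_1s)\,ds .
\]
This operator is nonnegative, and \eqref{rellich} gives $\|Q\|_{L^2\to L^2}\lesssim\delta^3h^{-2}/t_1=h^\eps$. It enlarges spectral supports for $\sqrt{-\Delta}$ by at most $C/t_1\ll1/h$. Hence, for fixed $j$ and small $h$, the function $f_j=Q^j\chi_hf$ satisfies $\tilde\chi_hf_j=f_j$. From $\chi_hf=\sum_{j<N}(1-Q)f_j+f_N$ we obtain
\begin{equation}\label{neumann}
U(t)\chi_hf=\sum_{j<N}\int\varrho(s)\,U(t-t_1s)\tilde\chi_h\big[1_{x\geq\delta}\,U(t_1s)f_j\big]ds+U(t)f_N .
\end{equation}
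Domination of the heat kernel gives $\|\tilde\chi_h\|_{L^2\to L^\infty}\lesssim h^{-1}$, and $\|f\|_{L^2}\lesssim\|f\|_{L^p}$ by the support assumption. So for $N>1/\eps$ the last term is $O(\|f\|_{L^p})$ in $L^p$. For the same reason we may restrict all the $s$-integrals, including those in $Q$, to $|s|\leq h^{-\eps}$.

The kernel of $U(t_1s)Q^j\chi_h$ is then $O(h^{-2})$. By finite speed of propagation, it is negligible and rapidly decreasing for $|X-X'|\geq h^{1-6\eps}$. Schur's test gives $\|U(t_1s)f_j\|_{L^p}\lesssim h^{-12\eps}\|f\|_{L^p}$, and this function is negligible outside a fixed bounded set. The hypothesis now applies to each bracket in \eqref{neumann}, and the lemma follows.\qed

\begin{thebibliography}{99}

\bibitem{BHS} D. Beltran, J. Hickman and C. D. Sogge, Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds, \emph{Anal. PDE} 13 (2020).

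\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $l^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015).

\bibitem{CFU} C. Chester, B. Friedman and F. Ursell, An extension of the method of steepest descents, \emph{Proc. Cambridge Philos. Soc.} 53 (1957).

\bibitem{GHLW} S. Gan, D. He, X. Li and S. Wu, On local smoothing estimates for wave equations, arXiv:2502.05973.

\bibitem{GLMX} C. Gao, B. Liu, C. Miao and Y. Xi, Square function estimates and local smoothing for Fourier integral operators, \emph{Proc. London Math. Soc.} 126 (2023); arXiv:2010.14390.

\bibitem{Gl} A. Glutsyuk, On infinitely many foliations by caustics in strictly convex open billiards, \emph{Ergodic Theory Dynam. Systems} 44 (2024); arXiv:2104.01362.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, A sharp square function estimate for the cone in $\R^3$, \emph{Ann. of Math.} 192 (2020).

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

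\bibitem{Iv1} O. Ivanovici, Counterexamples to Strichartz estimates for the wave equation in domains, \emph{Math. Ann.} 347 (2010).

\bibitem{Iv2} O. Ivanovici, Counterexamples to the Strichartz inequalities for the wave equation in general domains with boundary, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau and F. Planchon, Dispersion for the wave equation inside strictly convex domains II: the general case, arXiv:1605.08800.

\bibitem{ILP} O. Ivanovici, G. Lebeau and F. Planchon, New counterexamples to Strichartz estimates for the wave equation on a 2D model convex domain, arXiv:2008.02716.

\bibitem{Me} R. B. Melrose, Equivalence of glancing hypersurfaces, \emph{Invent. Math.} 37 (1976).

\bibitem{MT} R. B. Melrose and M. E. Taylor, \emph{Boundary problems for wave equations with grazing and gliding rays}, manuscript.

\bibitem{MS} W. P. Minicozzi II and C. D. Sogge, Negative results for Nikodym maximal functions and related oscillatory integrals in curved space, \emph{Math. Res. Lett.} 4 (1997).

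\bibitem{Mi} A. Miyachi, On some estimates for the wave equation in $L^p$ and $H^p$, \emph{J. Fac. Sci. Univ. Tokyo} 27 (1980).

\bibitem{OA} OpenAI, Critical local smoothing for the three-dimensional wave equation, preprint, 2026.

\bibitem{Pe} J. C. Peral, $L^p$ estimates for the wave equation, \emph{J. Funct. Anal.} 36 (1980).

\bibitem{RS} J. Rozendaal and R. Schippa, Local smoothing for rough wave equations, arXiv:2608.01440.

\bibitem{SSS} A. Seeger, C. D. Sogge and E. M. Stein, Regularity properties of Fourier integral operators, \emph{Ann. of Math.} 134 (1991).

\bibitem{SS94} H. F. Smith and C. D. Sogge, $L^p$ regularity for the wave equation with strictly convex obstacles, \emph{Duke Math. J.} 73 (1994).

\bibitem{SS95} H. F. Smith and C. D. Sogge, On the critical semilinear wave equation outside convex obstacles, \emph{J. Amer. Math. Soc.} 8 (1995).

\bibitem{So} C. D. Sogge, Propagation of singularities and maximal functions in the plane, \emph{Invent. Math.} 104 (1991).

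\bibitem{Wa} X. Wang, OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective, arXiv:2611.30274.

\bibitem{Wo} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$, \emph{Geom. Funct. Anal.} 10 (2000).

\end{thebibliography}

\end{document}
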